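\documentclass[a4paper]{article}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[a4paper,top=3cm,bottom=2cm,left=3cm,right=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\newcommand{\E}{\mathbf{E}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\RM}{\mathsf{R}}
\allowdisplaybreaks

\title{Randomised Bilateral Trade with Arbitrary Valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A buyer and a seller must choose at most one of many possible trades, such as a quantity or a bundle of goods. We study mechanisms that are truthful in expectation, individually rational and strongly budget balanced. With one possible trade, these are known to be the lotteries over fixed prices, so randomisation adds no power. With many trades this fails. We introduce a one-parameter family of \emph{ratio mechanisms}, which select the trade from the reports, and we prove that it is complete: as the number of trades grows, every mechanism is dominated, on randomly labelled instances, by a lottery over ratio mechanisms. The price distributions that survive are exactly those whose distribution function is operator monotone in the sense of L\"owner.

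As a consequence, the optimal approximation factor for social welfare under unrestricted valuations is exactly $2$, whereas lotteries over deterministic mechanisms achieve no constant. For monotone valuations over any collection of goods we obtain a $5/3$-approximation, whereas the optimal deterministic factor is $2$.
\end{abstract}

\section{Introduction}
In the classical bilateral trade problem \cite{ms} the only question is whether one item changes hands. Most negotiations must also settle \emph{what} is traded: how many units, which bundle, or which specification of a service. Both parties have private preferences over these options. A mechanism that mediates between them is commonly asked to have three properties.
\begin{itemize}
\item \emph{Dominant strategy incentive compatibility (DSIC)}: whatever the other party reports, an honest report maximises a trader's expected utility.
\item \emph{Individual rationality (IR)}: neither trader loses by taking part.
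\item \emph{Strong budget balance (SBB)}: the seller receives exactly what the buyer pays.
\end{itemize}

The known characterisations suggest that these properties leave room only for fixed prices. For one item, every such mechanism posts a price that is drawn independently of the reports \cite{hr,cp}. Gerstgrasser, Goldberg, de Keijzer, Lazos and Skopalik \cite{source} studied deterministic mechanisms for several identical units. They showed that under general increasing valuations a mechanism must commit to a single quantity and a single price, so it cannot use the reports to find a good trade. They asked how well the optimal social welfare can be approximated for such valuations, and recorded a bound of $(2e-1)/(e-1)\approx2.582$.

The obstacle is easy to describe. If two trades are offered at fixed prices, the traders may rank them differently, and each then wants to veto the other's favourite. We show that a suitable \emph{random} price removes this conflict. For a special family of price distributions, the buyer and the seller always rank all trades in the same order. We also show that, when there are many trades, there is essentially no other way to remove it.

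\paragraph{Our Contribution.}
Let $v_a$ and $c_a$ be the value and the cost of trade $a$. The \emph{ratio mechanism} with parameter $\kappa>0$ selects the trade that maximises $(v_a+\kappa)/(c_a+\kappa)$, and offers it at a random price with distribution function $p/(p+\kappa)$. It is DSIC for arbitrary valuations, and it is IR and SBB for every realisation of the price (Theorem~\ref{thm:ratio}).

Our main result, in Section~\ref{sec:char}, is a converse in two forms. First, lotteries over ratio mechanisms are the only symmetric mechanisms that are unaffected by listing a trade twice or by adding a trade with no surplus (Theorem~\ref{thm:exact}). Second, with no assumption beyond DSIC, IR and SBB, every mechanism is asymptotically dominated by such a lottery when the relevant trades sit at random positions in a long list (Theorem~\ref{thm:dom}). So in passing from one trade to many, the admissible price distribution functions shrink from the monotone functions to the operator monotone ones. The largest gain that can be secured on a trade of value $v$ and cost $c$ falls from $v-c$ to $(\sqrt v-\sqrt c)^2$.

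Section~\ref{sec:approx} draws the consequences for social welfare under independent priors. The table shows the optimal worst-case approximation factors.
\begin{center}
\begin{tabular}{lcc}
\hline
Valuations & Lotteries over deterministic mechanisms & All mechanisms\\
\hline
Unrestricted & unbounded & exactly $2$\\
Monotone, arbitrary goods & exactly $2$ & at most $5/3$\\
\hline
\end{tabular}
\end{center}
The upper bounds in the second row apply in particular to the multi-unit setting of \cite{source}.

\paragraph{Related Literature.}
The single-item characterisation is due to Hagerty and Rogerson \cite{hr} and to \v{C}opi\v{c} and Ponsat\'{\i} \cite{cp}; see \cite{cklt} for the deterministic case. Our Lemma~\ref{lem:lines} is a vector version of it. Deterministic characterisations in richer settings include Roberts' theorem \cite{roberts}, the fixed-proportion trading of Barber\`a and Jackson \cite{bj}, and \cite{source}, which is the work closest to ours. Nath and Sandholm \cite{ns} study budget balance with many alternatives, and point out how little is known about the structure of randomised strategyproof mechanisms there.

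Blumrosen and Dobzinski \cite{bd} gave an $e/(e-1)$-approximation for one item, and \cite{source} matched it for submodular multi-unit valuations. After improvements in \cite{kpv,cw,lrw,gk}, the best fraction of the welfare that a fixed price guarantees for one item was found to be $0.738024\ldots$ \cite{jgc,lin}. The papers \cite{gk,lin} also treat two units with submodular valuations. Our use of a differential inequality for the gains of posted prices follows this literature, in particular \cite{lrw}.

Truthfulness in expectation is known to be more powerful than universal truthfulness under computational constraints \cite{dd}, and in single-item trade when money may be burnt \cite{bns}. Our separation needs neither. If DSIC and IR are weakened to their Bayesian versions, half of the optimal gains from trade is achievable with multidimensional types \cite{bcwwx}.

Some of our mathematical ingredients are classical. Operator monotone functions were introduced by L\"owner \cite{loewner}. The logarithm of the maximal ratio is Funk's distance \cite{funk} on a shifted orthant. The symmetry of mixed derivatives used in Lemma~\ref{lem:lines} is related to John's equation for line integrals \cite{john}. The word ``clone'' is borrowed from voting theory \cite{tideman}.

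\section{Preliminaries}\label{sec:prelims}
There are $N$ mutually exclusive \emph{trades}, indexed by $a\in[N]$, and there is the option of not trading. The buyer has a vector of values $v\in\mathbb{R}_{\ge0}^N$ and the seller has a vector of costs $c\in\mathbb{R}_{\ge0}^N$. The seller values her endowment at $W\ge\max_a c_a$, and she retains value $W-c_a$ after trade $a$. We call $\theta=(v,c)$ a \emph{profile}. We write $(\theta,(w,\gamma))$ for the profile with one more trade, of value $w$ and cost $\gamma$. We consider two classes of valuations.
\begin{itemize}
\item \emph{Unrestricted valuations}: all of the above types are allowed.
\item \emph{Monotone valuations}: the seller owns finitely many goods, some of which may be identical. The trades are the non-empty bundles, $v$ and $c$ are non-decreasing under inclusion, and the bundle of all goods costs $W$.
\end{itemize}
For $k$ identical units and a seller's valuation $w$, taking $c_q=w(k)-w(k-q)$ places the increasing valuations of \cite{source} in the second class.

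A mechanism maps reports to a vector $x(v,c)\ge0$ of trade probabilities with $\sum_a x_a\le1$, and to an expected payment $t(v,c)$ from the buyer to the seller. Thus SBB is built in. The buyer's utility, the seller's utility relative to not trading, and the \emph{gain from trade} are
\[
U=v\cdot x-t,\qquad S=t-c\cdot x,\qquad G=U+S=(v-c)\cdot x .
\]
A mechanism is \emph{feasible} for a class of valuations if it is DSIC and IR on the whole class, in expectation over its own randomness. Explicitly, $U,S\ge0$ and
\begin{equation}\label{eq:ic}
U(v',c)\ge U(v,c)+(v'-v)\cdot x(v,c),\qquad S(v,c')\ge S(v,c)-(c'-c)\cdot x(v,c).
\end{equation}
So $U(\cdot,c)$ is convex with subgradient $x$, and $S(v,\cdot)$ is convex with subgradient $-x$. Our mechanisms need no report of $W$ beyond $c$. Our impossibility results also cover mechanisms that ask for one, since we may restrict attention to sellers with $W=\max_a c_a$.

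In the Bayesian setting, $v$ and $(c,W)$ are drawn independently from known distributions. Put
\[
V=\max_a v_a,\qquad G^*=\max_a\,(v_a-c_a)^+,
\]
and assume that $\E[V]<\infty$ and $0<\E[W]<\infty$. The social welfare of a mechanism is $SW=\E[W+G]$, and the optimum is $OPT=\E[W+G^*]$. A mechanism is an \emph{$\alpha$-approximation} if $OPT\le\alpha\cdot SW$.

\section{Characterisation}\label{sec:char}
\begin{definition}
For $\kappa>0$, the \emph{ratio mechanism} $\RM_\kappa$ selects a trade $a$ that maximises
\[
r_a=\frac{v_a+\kappa}{c_a+\kappa},
\]
breaking ties uniformly at random. It independently draws a price $p\ge0$ with distribution function $F_\kappa(p)=p/(p+\kappa)$. It executes $a$ at price $p$ if $c_a\le p\le v_a$, and otherwise does nothing.

For a measure $m$ on $(0,\infty)$ of mass at most $1$, the mechanism $\RM_m$ draws $\kappa$ from $m$ and runs $\RM_\kappa$. With the remaining probability it does nothing.
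\end{definition}

\begin{theorem}\label{thm:ratio}
The mechanism $\RM_\kappa$ is feasible for unrestricted valuations, and it is IR and SBB in every realisation. Its gain from trade is $\max_a g_\kappa(v_a,c_a)$, where
\[
g_\kappa(v,c)=\frac{\kappa\,\bigl((v-c)^+\bigr)^2}{(v+\kappa)(c+\kappa)} .
\]
\end{theorem}
\begin{proof}
IR and SBB are immediate. If $v_a\ge c_a$, the substitution $y=p+\kappa$ gives
\begin{align*}
\int_{c_a}^{v_a}(v_a-p)\,dF_\kappa(p)&=\kappa\,(r_a-1-\ln r_a),\\
\int_{c_a}^{v_a}(p-c_a)\,dF_\kappa(p)&=\kappa\,(\ln r_a-1+1/r_a).
\end{align*}
Denote these quantities by $\phi(r_a)$ and $\psi(r_a)$, and set $\phi=\psi=0$ on $(0,1]$. Both functions are non-decreasing.

Fix the seller's report $c$ and the buyer's true values $v$. Whatever the buyer reports, some trade $a$ is selected independently of the price, and it is executed only at prices $p\ge c_a$. His expected utility is therefore at most $\max_a\phi(r_a)$, and an honest report attains this. In the same way the seller gets at most $\max_a\psi(r_a)$, and an honest report attains this. Finally, for $r_a\ge1$ we have $\phi(r_a)+\psi(r_a)=\kappa(r_a-1)^2/r_a=g_\kappa(v_a,c_a)$.
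\end{proof}

We write $U_m$, $S_m$ and $G_m$ for the utilities and the gain of $\RM_m$. They are continuous functions of the profile. The next two theorems say that these mechanisms are all one needs.

\begin{definition}\label{def:clone}
A \emph{clone-proof rule} is a sequence $(\M_n)_{n\ge1}$, where $\M_n$ is a feasible mechanism for unrestricted valuations on $n$ trades, with the following properties.
\begin{enumerate}
\item[(i)] Each $\M_n$ is symmetric under renaming the trades.
\item[(ii)] There is a $b>0$ such that an added trade $(b,b)$ is executed with probability $0$, and leaves the utilities and the other probabilities unchanged.
\item[(iii)] At almost every profile, adding a copy of one of the trades leaves the seller's utility unchanged.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:exact}
Every $\RM_m$ is a clone-proof rule. Conversely, for every clone-proof rule there is a measure $m$ such that each $\M_n$ has the same trade probabilities and expected payment as $\RM_m$ at almost every profile.
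\end{theorem}

The conditions of Definition~\ref{def:clone} turn out to cost nothing when there are many trades. Fix $b>0$. For a profile $\theta$ on $n\le N$ trades, let $\theta^{[N]}$ be the random profile on $N$ trades that has the trades of $\theta$ at uniformly random distinct positions and $(b,b)$ at all other positions. On this profile $\RM_m$ gains exactly $G_m(\theta)$, for every $N$.

\begin{theorem}\label{thm:dom}
For each $N$ in an infinite set, let $\M^N$ be any feasible mechanism for unrestricted valuations on $N$ trades, and let $G^N$ be its gain from trade. Then there is a measure $m$ on $(0,\infty)$ of mass at most $1$ such that
\[
\liminf_{N}\ \E\bigl[G^N(\theta^{[N]})\bigr]\ \le\ \E\bigl[G_m(\theta)\bigr]
\]
for every finitely supported distribution of profiles $\theta$ with positive entries.
\end{theorem}

A function $F$ on an interval is \emph{operator monotone} if $F(A)\preceq F(B)$ whenever $A\preceq B$ are Hermitian matrices, of any size, with spectra in that interval. We use L\"owner's theorem in the following form (\cite{loewner}; see \cite[Section V.4]{bhatia}). A bounded function $F$ on $(0,\infty)$ with $F(0+)=0$ is operator monotone if and only if
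\begin{equation}\label{eq:loewner}
F(p)=\int_{(0,\infty)}\frac{p}{p+\kappa}\,dm(\kappa)
\end{equation}
for a finite measure $m$. The mass of $m$ is then $F(\infty)$.

\begin{corollary}\label{cor:one}
In the setting of Theorem~\ref{thm:dom}, let $\pi_N(v,c)$ be the probability that $\M^N$ executes the profitable trade in $(v,c)^{[N]}$, where $v>c>0$. There is an operator monotone function $F:(0,\infty)\to[0,1]$ such that
\[
\liminf_N\pi_N(v,c)\ \le\ F(v)-F(c)\ \le\ \frac{\sqrt v-\sqrt c}{\sqrt v+\sqrt c}\qquad\text{for all }v>c>0 .
\]
Conversely, for every such $F$ there are feasible mechanisms with $\pi_N(v,c)=F(v)-F(c)$ for all $N$.
\end{corollary}
\begin{proof}
With $F$ as in \eqref{eq:loewner} we have $G_m(v,c)=(v-c)(F(v)-F(c))$. This gives the first inequality and the converse. The second inequality holds because $\kappa(v-c)/((v+\kappa)(c+\kappa))$ is largest at $\kappa=\sqrt{vc}$.
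\end{proof}

The proofs of Theorems~\ref{thm:exact} and~\ref{thm:dom} are in Appendix~\ref{app}. In outline, they go as follows.
\begin{enumerate}
\item DSIC and SBB force the trade probabilities to be additive along lines: $x(v,c)=x(v,z)+x(z,c)$ when $z$ lies between $c$ and $v$.
\item Adding copies of a trade can only help the seller, and her utility is bounded. Replicating every trade many times therefore turns any mechanism into a clone-proof rule that dominates it.
\item A clone-proof rule never executes a trade that has a lower value and a higher cost than another one. For two trades, additivity then determines the rule on every line that crosses the diagonal at a positive point.
\item The remaining lines cross the diagonal at points $(-\kappa,-\kappa)$. As $\kappa$ grows, probability moves monotonically from one trade to the other. This yields a positive measure on $\kappa$, and with it \eqref{eq:loewner}.
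\item A Laplace transform argument shows that the price distribution determines the whole rule.
\end{enumerate}

For comparison we record what deterministic mechanisms can do. For identical units this is part of the characterisation in \cite{source}. Order the trades by inclusion in the monotone class, and let distinct trades be incomparable in the unrestricted class. Call a profile \emph{strict} if all costs are positive and $v_{a'}>v_a$ whenever $a'>a$.

\begin{proposition}\label{prop:det}
For each deterministic feasible mechanism, in either class, there is a trade $a$ such that no other trade is executed at any strict profile.
\end{proposition}
\begin{proof}
By IR, payments are non-negative, and they vanish when there is no trade. Suppose that $a$ is executed at price $p$ at a strict profile $(v,c)$, so that $p>0$. We claim that at every profile $(v',c')$ with $c'_a<p<v'_a$,
\begin{equation}\label{eq:det}
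U(v',c')\ge v'_a-p\qquad\text{and}\qquad S(v',c')\ge p-c'_a .
\end{equation}
Let $0<\eta<p$. Let $v^\circ$ equal $p+\eta$ on trades $\ge a$ and $0$ elsewhere. Let $c^\circ$ equal $p-\eta$ on trades $\le a$, and elsewhere a constant larger than all entries of $v^\circ$ and $v'$.

At $(v^\circ,c)$ the buyer can secure $\eta$, so he gets a trade $\ge a$ at a price of at most $p$. As the buyer $v$ does not gain by reporting $v^\circ$, this is trade $a$ at price $p$. Hence at $(v^\circ,c')$ the seller has positive utility, and by IR a trade $\ge a$ is executed at a price of at most $p+\eta$. By reporting $v^\circ$, the buyer $v'$ therefore gets at least $v'_a-p-\eta$.

At $(v^\circ,c^\circ)$ the seller can secure $\eta$, and IR leaves only trade $a$. Its price is $p$, by the seller's incentive constraints between $c$ and $c^\circ$. Hence at $(v',c^\circ)$ the buyer has positive utility, and by IR a trade $\le a$ is executed at a price of at least $p-\eta$. By reporting $c^\circ$, the seller $c'$ gets at least $p-\eta-c'_a$. Letting $\eta\to0$ proves \eqref{eq:det}.

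Now suppose that another trade $a'$ is executed at price $p'$ at a strict profile. We may assume that $a'\not\le a$. Let $0<\eta<\min\{p,p'\}$ and let $H$ be large. Let $v'$ equal $H$ on trades $\ge a'$ and $p+\eta$ elsewhere. Let $c'$ equal $0$ on trades $\le a$ and $p'-\eta$ elsewhere. By \eqref{eq:det}, $U\ge H-p'$ and $S\ge p$. But $U+S\le G^*=H-p'+\eta$, a contradiction.
\end{proof}

\section{Approximation Mechanisms}\label{sec:approx}
In the upper bounds we scale money so that $\E[W]=1$. For a buyer type $v$, let $\bar G=\E[G^*\mid v]$ and $\bar c=V-\bar G$. Since $V-W\le G^*\le V$, independence gives $0\le\bar c\le1$.

\begin{lemma}\label{lem:jensen}
The gain of $\RM_\kappa$ satisfies
$\displaystyle \E[G\mid v]\ge\frac{\kappa\bar G^2}{(V+\kappa)(\bar c+\kappa)}$.
\end{lemma}
\begin{proof}
If $G^*>0$, an efficient trade $a$ has $v_a\le V$ and $c_a\le V-G^*$. By Theorem~\ref{thm:ratio},
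\[
G\ge\frac{\kappa\,(G^*)^2}{(V+\kappa)(V-G^*+\kappa)} .
\]
The right-hand side is convex in $G^*\in[0,V]$, so Jensen's inequality applies.
\end{proof}

\begin{theorem}\label{thm:two}
For unrestricted valuations the following hold.
\begin{enumerate}
\item[(a)] The ratio mechanism with $\kappa=2\,\E[W]$ is a $2$-approximation.
\item[(b)] For every $\varepsilon>0$ and all large $N$, there is an instance on which no feasible mechanism is a $(2-\varepsilon)$-approximation.
\item[(c)] For every $N$, there is an instance on which no lottery over deterministic feasible mechanisms has a factor below $N/2$.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) We have $\bar c\le1$ and $V\le\bar G+1$. With $\kappa=2$, Lemma~\ref{lem:jensen} gives
\[
1+\E[G\mid v]-\frac{1+\bar G}{2}\ \ge\ \frac{2\bar G^2}{3(\bar G+3)}-\frac{\bar G-1}{2}\ =\ \frac{(\bar G-3)^2}{6(\bar G+3)}\ \ge\ 0 .
\]
Taking the expectation over $v$ gives $SW\ge OPT/2$.

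(b) Let $W=1$ and let every trade cost $1$. The buyer values one uniformly random trade at $4$ and all others at $1$. Then $OPT=4$. Suppose that for infinitely many $N$ some feasible mechanism is a $(2-\varepsilon)$-approximation. Apply Corollary~\ref{cor:one} to these mechanisms, with $b=1$. It gives $\liminf\pi_N(4,1)\le1/3$, so $\liminf SW\le1+3\cdot\frac13=2$. This is a contradiction.

(c) Let $W=1/N$ and let every trade cost $1/N$. The buyer values one uniformly random trade at $1$ and all others at $0$. Then $OPT=1$. By Proposition~\ref{prop:det}, every deterministic feasible mechanism has $SW\le2/N$.
\end{proof}

For monotone valuations we can also post a fixed price for the bundle of all goods, which has value $V$ and cost $W$. Put
\[
K(p)=\E[(p-W)^+],\qquad L(p)=\E[(V-p)^+].
\]
By independence, price $p$ has expected gain $\mathbf{Pr}[W\le p]\,L(p)+\mathbf{Pr}[V\ge p]\,K(p)$. This expression is upper semicontinuous and tends to $0$ as $p\to\infty$, so a best price exists.

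\begin{lemma}\label{lem:price}
Suppose that every price for the bundle of all goods has expected gain at most $\Gamma$. Let $1<T<P$ and $y=K(T)$. Then
\[
\frac{L(T)}{K(T)}\le\frac{L(P)}{K(P)}+\Gamma\!\int_T^P\!\frac{dp}{K^2},\qquad
\frac{L(P)}{K(P)}\le\Gamma\!\int_P^\infty\!\frac{dp}{K^2},\qquad
y\!\int_T^\infty\!\frac{dp}{K^2}\le2T-y-\frac{T(T-1)}{y}.
\]
\end{lemma}
\begin{proof}
For almost every $p$, the expected gain equals $K'L-KL'=-K^2\,(L/K)'$. Integrating gives the first two inequalities. For $p\ge T$, convexity gives $K(p)\ge yp/T$ and $K(p)\ge p-1$. Since $T-1\le y<T$, these two lines meet at $T/(T-y)\ge T$. Using the first bound before this point and the second after it gives the third inequality.
\end{proof}

\begin{theorem}\label{thm:mono}
For monotone valuations the following hold.
\begin{enumerate}
\item[(a)] The best price for the bundle of all goods is a $2$-approximation. No lottery over deterministic feasible mechanisms guarantees a smaller factor for all collections of goods.
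\item[(b)] The better of this price and the ratio mechanism with $\kappa=\frac65\,\E[W]$ is a $5/3$-approximation.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) Let $\Gamma$ be the expected gain of the best price. Lemma~\ref{lem:price} gives $L(T)\le2T\Gamma$ for all $T>1$, so $L(1)\le2\Gamma$. Hence $OPT\le1+\E[V]\le2+L(1)\le2(1+\Gamma)$.

For the lower bound take $d$ distinct goods. Let $X$ and $Y$ be independent random sets, each containing every good independently with probability $q=d^{-2/3}$. For a non-empty bundle $a$, let
\[
v_a=\mathbf 1[X\subseteq a]+|a|/d^2,\qquad c_a=\mathbf 1[Y\cap a\ne\varnothing]+|a|/d^2 .
\]
With probability $1-o(1)$ the sets $X$ and $Y$ are non-empty and disjoint, so $OPT\ge2-o(1)$. All these profiles are strict. A fixed bundle $a$ has a gain of at most $1$, and its gain is positive only if $X\subseteq a$ and $Y\cap a=\varnothing$. This has probability $(1-q)^d=o(1)$. By Proposition~\ref{prop:det}, $SW\le1+o(1)$.

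(b) Let $\Gamma$ be the larger of the two expected gains, and let $G$ be the gain of $\RM_\kappa$. Put
\[
\kappa=T=\tfrac65,\qquad P=\tfrac{17}{2},\qquad \lambda=\tfrac{169}{180},\qquad \rho=\tfrac{115}{216},\qquad \rho'=0.031 .
\]
For $A\in[0,1]$ let $B=(1-A)^2/(4\lambda\kappa)$. By Lemma~\ref{lem:jensen} and the inequality of arithmetic and geometric means,
\begin{equation}\label{eq:amgm}
\bar G-\lambda\,\E[G\mid v]\ \le\ A\,(V-\bar c)+B\,(V+\kappa)(\bar c+\kappa).
\end{equation}

First take $A=5/18$, so that $B=25/216$. The coefficient of $\bar c$ in \eqref{eq:amgm} is $B(V-T)$. If $V\le T$, the right-hand side is largest at $\bar c=0$ and $V=T$, where it equals $2/3$. If $V\ge T$, it is largest at $\bar c=1$, where it equals $2/3+\rho(V-T)$.

Next take $A=7/50$. The coefficient of $\bar c$ is now positive, and at $\bar c=1$ the right-hand side is at most $0.5011V+0.2933$. For $V\ge P$,
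\[
0.5011V+0.2933\ \le\ 0.5014V+0.2912\ \le\ \tfrac23+\rho(V-T)-\rho'(V-P).
\]

In all cases the left-hand side of \eqref{eq:amgm} is at most $\frac23+\rho(V-T)^+-\rho'(V-P)^+$. Therefore
\begin{equation}\label{eq:sum}
\E[G^*]\le\lambda\Gamma+\tfrac23+\rho L(T)-\rho'L(P).
\end{equation}
Let $y=K(T)$. We have $K(P)\le P$. Since $K'\le1$, we also have $\int_P^\infty K^{-2}\ge1/K(P)$. So Lemma~\ref{lem:price} gives
\begin{align*}
\rho L(T)-\rho'L(P)
&\le\Gamma\Bigl(\rho y\int_T^P\frac{dp}{K^2}+\bigl(\rho y-\rho'K(P)\bigr)^+\int_P^\infty\frac{dp}{K^2}\Bigr)\\
&\le\Gamma\Bigl(\rho\bigl(2.4-y-0.24/y\bigr)-\min\{\rho y/P,\ \rho'\}\Bigr)\\
&\le\Gamma\,\max\Bigl\{\rho\bigl(2.4-2\sqrt{0.24\cdot19/17}\,\bigr),\ \rho\bigl(2.4-2\sqrt{0.24}\,\bigr)-\rho'\Bigr\}\\
&\le0.7264\,\Gamma .
\end{align*}
As $\lambda+0.7264<5/3$, inequality \eqref{eq:sum} yields $OPT=1+\E[G^*]\le\frac53(1+\Gamma)$.
\end{proof}

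Theorems~\ref{thm:exact} and~\ref{thm:dom}, and the lower bound in Theorem~\ref{thm:two}(b), use incentive compatibility on the whole unrestricted class. They do not apply to mechanisms that are truthful only for monotone valuations. For that class we have not determined the optimal randomised factor. It lies between the single-item value $1.354\ldots$ \cite{jgc,lin} and $5/3$.

\appendix
\section{Proof of the Characterisation}\label{app}
Throughout this appendix valuations are unrestricted, and ``almost every'' (a.e.) refers to Lebesgue measure. A \emph{line} is a map $z(s)=z_0+se$, restricted to the interval of parameters on which all coordinates are positive. For $s>s'$ we consider the profile $(v,c)=(z(s),z(s'))$. The map $(z_0,e,s,s')\mapsto(v,c)$ is a submersion. So a statement holds for a.e.\ profile if and only if it holds for a.e.\ line and a.e.\ $s>s'$, and the same is true in the other smooth parametrisations of lines used below.

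We begin with three lemmas about arbitrary feasible mechanisms.

\begin{lemma}[Additivity]\label{lem:lines}
The allocation $x$ of a feasible mechanism is Lebesgue measurable. On a.e.\ line there is a locally bounded vector function $A$ such that
\[
x(z(s),z(s'))=A(s)-A(s')\qquad\text{for a.e.\ }s>s'.
\]
With $f=e\cdot A$, we have $S(z(s),z(s'))=\int_{s'}^s(f(s)-f(\tau))\,d\tau$ for a.e.\ $s>s'$.
\end{lemma}
\begin{proof}
For each $c$ we have $x=\nabla_vU$ for a.e.\ $v$, so $S=(v-c)\cdot x-U$ is measurable in $v$. It is continuous in $c$ on the open orthant, and hence jointly measurable. So are $x$, which equals $-\nabla_cS$ a.e., and $U$.

The identities $\nabla_vU=x=-\nabla_cS$ hold in the sense of distributions. From $t=v\cdot x-U=c\cdot x+S$ we get
\[
\partial_{v_j}t=\sum_i v_i\,\partial_{v_j}x_i,\qquad \partial_{c_l}t=\sum_i c_i\,\partial_{c_l}x_i .
\]
Equate the mixed derivatives of $t$, and use $\partial_{v_j}x_i=\partial_{v_i}x_j$. This gives
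\[
\sum_i(v_i-c_i)\,\partial_{v_i}\partial_{c_l}x_j=0\qquad\text{for all }j,l .
\]
Since $v-c=(s-s')e$, the function $x(z_0+se,z_0+s'e)$ is annihilated by $\partial_s\partial_{s'}$ on $\{s>s'\}$. On a.e.\ line it therefore equals $A(s)-\tilde A(s')$ for a.e.\ $s>s'$, with $A$ and $\tilde A$ locally bounded. It remains to show that $A=\tilde A$ a.e.

Put $f=e\cdot A$ and $\tilde f=e\cdot\tilde A$. Both utilities vanish when $v=c$. Integrating the subgradients along the line gives, for a.e.\ $s>s'$,
\[
U=\int_{s'}^s\bigl(f(\tau)-\tilde f(s')\bigr)d\tau,\qquad S=\int_{s'}^s\bigl(f(s)-\tilde f(\tau)\bigr)d\tau .
\]
Their sum is $G=(s-s')(f(s)-\tilde f(s'))$. So $\int_{s'}^s(f-\tilde f)=0$, and $f=\tilde f$ a.e.

Take a generic direction $e$ with positive entries. At Lebesgue points of $f$, the formula for $U$ shows that $U(c+he,c)=o(h)$ as $h\downarrow0$. This holds for a.e.\ $c$. As $U(\cdot,c)$ is non-negative and non-decreasing, $U(v,c)=o(\|v-c\|)$. By convexity, $x(v,c)\to0$ as $v\to c$. Hence on a.e.\ line, whatever its direction, $A(s')=\tilde A(s')$ at a.e.\ Lebesgue point $s'$ of $A$.
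\end{proof}

\begin{lemma}[Comparison]\label{lem:compare}
Suppose that two feasible mechanisms satisfy $S\le S'$ a.e., and that $G'$ is continuous. Then $G\le G'$ at every profile with positive entries.
\end{lemma}
\begin{proof}
On a generic line, let $d$ be the function $f$ of Lemma~\ref{lem:lines} for the second mechanism minus that for the first. Let $\bar d(s)$ be the mean of $d$ over $[s',s]$. The hypothesis says that $d(s)\ge\bar d(s)$ for a.e.\ $s>s'$. So $\bar d$ is non-decreasing, and if $s'$ is a Lebesgue point then $d(s')\le\bar d(s)\le d(s)$. Thus $G'-G=(s-s')(d(s)-d(s'))\ge0$ a.e.

A subgradient $\xi$ of a convex function $h$ at an interior point $z$ satisfies
\[
\xi\cdot e\le\operatorname*{ess\,lim\,sup}_{z'\to z}\nabla h(z')\cdot e\qquad\text{for every }e.
\]
Apply this to $S(v,\cdot)$ with $e=c-v$. As $G'$ is continuous, we get $G\le G'$ for a.e.\ $v$ and every positive $c$. Now apply it to $U(\cdot,c)$ with $e=v-c$ to cover every positive $v$.
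\end{proof}

\begin{lemma}[Removal]\label{lem:remove}
Let $\M'$ be a feasible mechanism on $n+1$ trades with $x'_{n+1}(\theta,(b,b))=0$ for all $\theta$. Let $\M$ be the mechanism $\theta\mapsto\M'(\theta,(b,b))$ on $n$ trades. Then for a.e.\ $\theta$ and every $w\ge0$,
\[
S'(\theta,(w,\gamma))\downarrow S(\theta)\qquad\text{as }\gamma\to\infty .
\]
\end{lemma}
\begin{proof}
By \eqref{eq:ic}, the probability of a trade is non-decreasing in its value and non-increasing in its cost. So for $\gamma\ge b$ we have $x'_{n+1}(\theta,(b,\gamma))=0$, and hence $S'(\theta,(b,\gamma))=S(\theta)$. Wherever $S(v,\cdot)$ is differentiable, the allocations agree as well, and so $U'(\theta,(b,\gamma))=U(\theta)$. By continuity in $v$, for a.e.\ $c$ this holds for all positive $v$ and all $\gamma\ge b$.

IR gives $(\gamma-w)\,x'_{n+1}(\theta,(w,\gamma))\le\max_av_a$. So $x'_{n+1}\to0$ as $\gamma\to\infty$, and \eqref{eq:ic} shows that $U'(\theta,(w,\gamma))\to U(\theta)$ for every $w$. When convex functions converge pointwise, their subgradients converge wherever the limit is differentiable \cite[Theorem 24.5]{rock}. Thus $x'_a\to x_a$ for $a\le n$, outside a null set of $\theta$ that does not depend on $w$.

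Finally, $S'$ is convex, non-increasing and non-negative as a function of $\gamma$, so $\gamma\,x'_{n+1}\to0$. It follows that $G'\to G$, and hence that $S'\to S$.
\end{proof}

For the next three lemmas, fix a clone-proof rule $(\M_n)$ and write $S^{(n)}$ for the seller's utility in $\M_n$. Say that trade $j$ is \emph{dominated} by trade $a$ if $v_j<v_a$ and $c_j>c_a$.

\begin{lemma}\label{lem:dominated}
At a.e.\ profile with a dominated trade, that trade has probability $0$. Deleting it changes neither the seller's utility nor the other probabilities.
\end{lemma}
\begin{proof}
Fix a generic profile $\theta$ on $n$ trades, and one of its trades $a$. The function $\gamma\mapsto S^{(n+1)}(\theta,(v_a,\gamma))$ is non-increasing. It equals $S^{(n)}(\theta)$ at $\gamma=c_a$ by Definition~\ref{def:clone}(iii), and it has the same limit at infinity by Lemma~\ref{lem:remove}. So it is constant, and the added trade has probability $0$ for all $\gamma>c_a$.

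This probability stays $0$ when the value of the added trade is lowered to any $w<v_a$. Hence $S^{(n+1)}(\theta,(w,\gamma))$ is constant for $\gamma>c_a$, and by Lemma~\ref{lem:remove} it equals $S^{(n)}(\theta)$. Differentiating in $c$ gives the claim about the other probabilities.
\end{proof}

By Lemma~\ref{lem:lines} there is a non-decreasing $F:(0,\infty)\to[0,1]$ with $F(0+)=0$ such that, for a.e.\ $v>c$, the mechanism $\M_1$ trades with probability $F(v)-F(c)$ and
\[
S^{(1)}(v,c)=\int_c^v(p-c)\,dF(p).
\]

\begin{lemma}\label{lem:monotone}
The function $F$ is operator monotone.
\end{lemma}
\begin{proof}
In this proof $v$, $c$ and $c'$ are scalars. We study $\M_2$ on the lines $z(s)=(s,\,s+\delta(s))$, where $\delta$ is affine with slope $\sigma$.

\emph{Lines that cross the diagonal.} Suppose that $\delta(s_0)=0$ for some $s_0>0$, and let $s'<s_0<s$. If $\sigma<0$, then trade $2$ is dominated, so $A_2(s)=A_2(s')$. If $\sigma>0$, then trade $1$ is dominated, so $A_2(s)-A_2(s')=F(z_2(s))-F(z_2(s'))$. In both cases this determines $A_2$ on the whole line, up to a constant. So on a.e.\ such line, and for a.e.\ $s>s'$ in any position relative to $s_0$,
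\begin{equation}\label{eq:cross}
x_2=0\ \text{ if }\sigma<0,\qquad x_2=F(z_2(s))-F(z_2(s'))\ \text{ if }\sigma>0 .
\end{equation}

\emph{An integral identity.} Take generic $0<c<v$ and $\varepsilon>0$. In particular, $F$ is continuous at $c$ and differentiable at $v$. Let the buyer report $(v,v+\varepsilon)$ and let the seller report $(c,\gamma)$. As $\gamma\uparrow c$, the seller's utility tends to $S^{(1)}(v+\varepsilon,c)$ by Lemma~\ref{lem:dominated}. As $\gamma\to\infty$, it tends to $S^{(1)}(v,c)$ by Lemma~\ref{lem:remove}. Therefore
\[
\int_c^\infty x_2\,d\gamma=\int_v^{v+\varepsilon}(p-c)\,dF(p)=\varepsilon\,(v-c)\,\bigl(F'(v)+o(1)\bigr)\qquad(\varepsilon\to0).
\]
Substitute $\gamma=c+\varepsilon-\varepsilon\lambda(v-c)$ with $\lambda<1/(v-c)$. The line through the two reports has $\sigma=\varepsilon\lambda$, and it crosses the diagonal at $v-1/\lambda$. By \eqref{eq:cross}, $x_2=0$ for $\lambda<0$, and $x_2=F(v)-F(c)+o(1)$ for $\lambda>1/v$. On the remaining range write $\lambda=1/(v+\kappa)$, so that $\delta(s)=\varepsilon(s+\kappa)/(v+\kappa)$. With $Q(c)=(F(v)-F(c))/(v-c)$ we obtain
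\begin{equation}\label{eq:moment}
F'(v)=Q(c)-\frac{F(v)-F(c)}{v}+\int_0^\infty x_2(z(v),z(c))\,\frac{d\kappa}{(v+\kappa)^2}+o(1).
\end{equation}

\emph{Removing the dependence on $v$.} Fix generic $0<c<c'$, and put $\Delta=F(c')-F(c)$. For $\eta>0$ and $\kappa>-c$ define
\[
\nu(\kappa,\eta)=x_2\Bigl((c',\,c'+\eta),\ \bigl(c,\ c+\eta\tfrac{c+\kappa}{c'+\kappa}\bigr)\Bigr).
\]
The cost of trade $2$ increases with $\kappa$, so $\nu$ is non-increasing in $\kappa$. For $\kappa<0$, \eqref{eq:cross} gives $\nu=\Delta+o(1)$ as $\eta\to0$, outside a null set. Hence $0\le\nu\le\Delta+o(1)$ for $\kappa>0$.

For generic $v>c'$, subtract \eqref{eq:moment} for $c'$ from \eqref{eq:moment} for $c$. By Lemma~\ref{lem:lines}, the difference of the two probabilities in the integrals is $x_2(z(c'),z(c))$. Since $\int_0^\infty(v+\kappa)^{-2}d\kappa=1/v$, we get
\begin{equation}\label{eq:diff}
Q(c)-Q(c')=\int_0^\infty\Bigl(\Delta-\nu\bigl(\kappa,\ \varepsilon\tfrac{c'+\kappa}{v+\kappa}\bigr)\Bigr)\frac{d\kappa}{(v+\kappa)^2}+o(1).
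\end{equation}
Let
\[
\nu_J(\kappa)=\frac1J\int_{\exp(-2J)}^{\exp(-J)}\nu(\kappa,\eta)\,\frac{d\eta}{\eta}.
\]
By Helly's selection theorem, a subsequence of $(\nu_J)$ converges pointwise to a non-increasing function $\bar\nu:(0,\infty)\to[0,\Delta]$. This function does not depend on $v$.

Average \eqref{eq:diff} over $\varepsilon$ with the same weights. The factor $(c'+\kappa)/(v+\kappa)$ lies in $[c'/v,1]$, so dropping it changes the average by $O(1/J)$. In the limit,
\[
Q(c)-Q(c')=\int_0^\infty\frac{\Delta-\bar\nu(\kappa)}{(v+\kappa)^2}\,d\kappa=\int_{[0,\infty]}\frac{d\mu(\kappa)}{v+\kappa}.
\]
Here $\mu$ is the positive measure of mass $\Delta$ on $[0,\infty]$ whose distribution function equals $\Delta-\bar\nu$ a.e.

\emph{Conclusion.} By the definition of $Q$,
\[
Q(c)-Q(c')=\frac{\Delta}{v-c}-\frac{(c'-c)\,(F(v)-F(c'))}{(v-c)(v-c')} .
\]
Solving for $F(v)$ gives
\[
F(v)=F(c')+\frac{1}{c'-c}\int_{[0,\infty]}\frac{(v-c')(c+\kappa)}{v+\kappa}\,d\mu(\kappa),
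\]
where the integrand is $v-c'$ at $\kappa=\infty$. This holds for a.e.\ $v>c'$. It then holds for all $v>c'$, because $F$ is monotone and the right-hand side is continuous.

For finite $\kappa$ the integrand equals $(c+\kappa)\bigl(1-\frac{c'+\kappa}{v+\kappa}\bigr)$. This is operator monotone in $v$, because inversion reverses the order of positive definite matrices. So $F$ is operator monotone on $(c',\infty)$. As $c'$ can be taken arbitrarily small, the lemma follows.
\end{proof}

By L\"owner's theorem, $F$ has the form \eqref{eq:loewner} for a measure $m$ of mass at most $1$.

\begin{lemma}\label{lem:unique}
For every $n$, we have $S^{(n)}=S_m$ at a.e.\ profile with $v_a>c_a$ for all $a$.
\end{lemma}
\begin{proof}
We use induction on $n$. The case $n=1$ holds by the choice of $m$. Note that equality of the seller's utilities a.e.\ on an open set implies equality of the allocations a.e.\ on that set. Note also that $\RM_m$ ignores dominated trades and unprofitable trades.

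Let $n\ge2$. Fix a generic line for the first $n-1$ coordinates, with all slopes positive, and parametrise it so that $z_1(s)=s$. Extend it by $z_n(s)=s+\delta(s)$, where $\delta$ is affine with slope $\sigma$. Let $D_\delta(s,s')$ be the probability of trade $n$ at $(z(s),z(s'))$ under $\M_n$, minus the same probability under $\RM_m$. By Lemma~\ref{lem:lines}, $D_\delta$ is additive along the line.

Suppose that $\delta$ vanishes at a point of the line inside the open orthant, and take $s'$ and $s$ on opposite sides of it. If $\sigma<0$, then trade $n$ is dominated. If $\sigma>0$, then trade $1$ is dominated, and the induction hypothesis applies to the other trades. In both cases $D_\delta(s,s')=0$. By additivity,
\begin{equation}\label{eq:vanish}
D_\delta=0\ \text{ a.e.\ on a.e.\ line on which $z_1$ and $z_n$ cross.}
\end{equation}

Now fix generic parameters $s'<s$ and $\varepsilon>0$. Let the first $n-1$ trades be given by $z(s)$ and $z(s')$. Let trade $n$ have value $s+\varepsilon$ and cost $\gamma$. The seller's utilities under the two mechanisms agree for $\gamma\le s'$, by Lemma~\ref{lem:dominated}, induction and continuity. They agree in the limit $\gamma\to\infty$, by Lemma~\ref{lem:remove} and induction. So $D$ integrates to zero over $\gamma>s'$. In terms of the slope of $\delta(\tau)=\varepsilon+\sigma(\tau-s)$, this reads
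\[
\int_0^{\varepsilon/(s-s')}D_\delta(s,s')\,d\sigma=0 .
\]
Negative slopes do not appear, because then $\delta$ vanishes beyond $s$ and \eqref{eq:vanish} applies.

Use this identity for two generic values $s_1<s_2$ of $s'$, and subtract. Slopes between $\varepsilon/(s-s_1)$ and $\varepsilon/(s-s_2)$ contribute nothing by \eqref{eq:vanish}, since $\delta$ then vanishes between $s_1$ and $s_2$. For $\beta,\sigma>0$, let $h(\beta,\sigma)=D_\delta(s_2,s_1)$ with $\delta(\tau)=\beta+\sigma(\tau-s_1)$. Additivity gives
\[
\int_0^{\varepsilon/(s-s_1)}h\bigl(\varepsilon-\sigma(s-s_1),\,\sigma\bigr)\,d\sigma=0\qquad\text{for a.e.\ }s>s_2\text{ and }\varepsilon>0 .
\]
Multiply by $\exp(-u\varepsilon)$, where $u>0$, and integrate over $\varepsilon$. This shows that the Laplace transform
\[
\hat h(u,u')=\int_0^\infty\!\!\int_0^\infty h(\beta,\sigma)\exp(-u\beta-u'\sigma)\,d\beta\,d\sigma
\]
vanishes at $(u,\,u(s-s_1))$. Since $|h|\le1$, the transform is analytic on $(0,\infty)^2$. It vanishes on an open set, so it vanishes identically, and $h=0$ a.e.

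As $s_1<s_2$ were arbitrary generic parameters, we conclude that $D=0$ at a.e.\ profile with $v_n>v_1$ and $c_n>c_1$ whose first $n-1$ trades are profitable. (Positive slopes are covered by $h=0$, and negative slopes by \eqref{eq:vanish}.) Integrating in $c_n$ from infinity shows that $S^{(n)}=S_m$ at these profiles. If $v_n>v_1$ and $c_n<c_1$, then trade $1$ is dominated and induction applies. The case $v_n<v_1$ follows by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
By Theorem~\ref{thm:ratio}, $\RM_m$ is feasible. It is symmetric, it executes a trade $(b,b)$ with probability $0$, and for each $\kappa$ its utilities depend only on $\max_a r_a$. So it is clone-proof.

For the converse, take $m$ as above and let $U$ be the buyer's utility in $\M_n$. By Lemma~\ref{lem:unique}, the allocations of $\M_n$ and $\RM_m$ agree at a.e.\ profile in which all trades are profitable, and hence so do the buyer's utilities. By continuity, for a.e.\ $c$ we have $U(v,c)=U_m(v,c)$ for all $v\ge c$.

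Fix such a $c$ and any positive $v$. Let $\bar v$ be the coordinatewise maximum of $v$ and $c$, and put $v^h=\bar v+h(\bar v-v)\ge c$ for $h>0$. By monotonicity and convexity,
\[
0\le U(\bar v,c)-U(v,c)\le\frac{U_m(v^h,c)-U_m(\bar v,c)}{h}.
\]
The vectors $v^h$ and $\bar v$ differ only on trades with $v^h_a-c_a=O(h)$. As $F$ is continuous, the numerator is $o(h)$. Hence $U(v,c)=U_m(\bar v,c)=U_m(v,c)$. Differentiating in $v$ shows that the allocations agree a.e., and then so do the payments.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dom}]
Average $\M^N$ over all permutations of the trades. This preserves feasibility and the quantities $\E[G^N(\theta^{[N]})]$. Fix a non-principal ultrafilter on the given set of values of $N$. For a profile $\theta$ on $n$ trades, append $N-n$ trades $(b,b)$. Let $\B_n(\theta)$ consist of the limits, along the ultrafilter, of the two utilities and the first $n$ probabilities. These limits exist because $0\le U,S\le G^*$.

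The appended trades have no surplus, so $\B_n$ is a symmetric feasible mechanism. By symmetry, each appended trade has probability at most $1/(N-n)$ before the limit. So $(\B_n)$ satisfies conditions (i) and (ii) of Definition~\ref{def:clone}. The gain of $\B_n$ at $\theta$ is the ultrafilter limit of $\E[G^N(\theta^{[N]})]$. It therefore suffices to bound this gain by $G_m(\theta)$.

For a vector $\ell=(\ell_1,\dots,\ell_n)$ of positive integers, define a feasible mechanism $\B^\ell$ on $n$ trades as follows. It lists trade $a$ exactly $\ell_a$ times, runs $\B_{\ell_1+\dots+\ell_n}$, and adds up the probabilities of the copies. Let $S^\ell$ be the seller's utility in $\B^\ell$. Apply Lemma~\ref{lem:remove} to $\B^{(\ell,1)}$. For a.e.\ $\theta$ and every $a$ it gives
\[
S^\ell(\theta)\le S^{(\ell,1)}(\theta,(v_a,c_a)).
\]
So outside one null set of profiles, $S^\ell(\theta)$ is non-decreasing in each $\ell_a$. It is also bounded, so it converges as $\min_a\ell_a\to\infty$.

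Let $\M_n$ be the limit of $\B^{(j,\dots,j)}$ along a non-principal ultrafilter in $j$, the same one for all $n$. The mechanisms $\M_n$ are feasible, and they inherit conditions (i) and (ii). Adding a copy of trade $a$ replaces $\ell_a=j$ by $\ell_a=2j$, which does not change the limit of $S^\ell(\theta)$ for a.e.\ $\theta$. So condition (iii) holds as well.

By Theorem~\ref{thm:exact}, $(\M_n)$ coincides a.e.\ with some $\RM_m$. The seller's utility in $\B_n$ is $S^{(1,\dots,1)}$, which is at most $S_m$ a.e. By Lemma~\ref{lem:compare}, the gain of $\B_n$ is at most $G_m$ at every profile with positive entries.
\end{proof}

\end{document}
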